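# Non-linear Néron blowups and smooth stacks without the resolution property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Néron blowup of $\mathrm{SL}_n$ over affine $3$-space that is smooth and affine with connected fibres, but has no faithful representation, even over the completed local ring at the origin. We deduce that all smooth affine group schemes over a regular noetherian ring $R$ are linear if and only if $\dim R\le 2$. We answer negatively, over every field, Totaro's question whether smooth stacks with affine diagonal have the resolution property. Such a stack need not even be a quotient stack étale locally. We also show that a quotient of $\mathrm{SL}_n$ by a smooth closed subgroup with connected fibres over the affine plane need not be a scheme.

## 1. Introduction

Mayeux, Richarz and Romagny [MRR] extended Néron blowups from discrete valuation rings to arbitrary bases, and used the resulting group schemes as structure groups for bundles and shtukas. Most tools for studying a structure group $G$ start from a closed embedding $G\subset \mathrm{GL}_r$. If one exists, $G$ is called *linear*. We determine when a Néron blowup of $\mathrm{SL}_n$ is linear, and use the method to settle three general questions.

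### The questions and previous results

**Is every smooth affine group scheme over a regular ring linear?** This holds over fields and Dedekind rings [BT, 1.4.5]. The best general result is that it holds over regular rings of dimension at most $2$; see Thomason [Th] and [SGA3, VI$_B$, §13]. Reductive group schemes over normal noetherian rings of any dimension are linear [Th], and Gille [Gi] characterized the linear reductive group schemes over any base. Grothendieck's non-linear tori, recalled in [Gi], live over singular bases and are linear étale locally.

**Does every smooth stack over a field with affine diagonal have the resolution property?** This is Question 2 of Totaro [To]. The *resolution property* says that every coherent sheaf is a quotient of a vector bundle. For stacks of finite type with affine stabilizers, it implies that the stack is a *quotient stack* $[Z/\mathrm{GL}_r]$ with $Z$ an algebraic space [To, Gr].

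Edidin, Hassett, Kresch and Vistoli gave a singular counterexample [EHKV, Example 3.12]. Every non-quotient stack listed in the 2026 survey [AHL, §2.1] is singular or has non-affine diagonal. On the positive side, Alper, Hall and Rydh [AHR] proved that stacks with affine diagonal are étale locally quotient stacks near points with linearly reductive stabilizer.

**Is $G/H$ a scheme when $H\subset G$ are smooth affine group schemes with connected fibres over a regular base, with $H$ closed?** Over a base of dimension at most $1$, this holds by Anantharaman [An]. Without the connectedness of $H$, Raynaud gave counterexamples in dimension $2$ [Ra, Ch. X]. See also [Če, §1.2.3].

### New results

All three questions have negative answers, in every characteristic.

In §4 we construct an integer $n$ and a closed subgroup $H\subset \mathrm{SL}_n$ over $\mathbb Z[u,v]$. It is smooth and commutative, with connected fibres. Let $\mathcal G$ be the Néron blowup of $\mathrm{SL}_n$ over $\mathbb Z[u,v,t]$ in $H$ along $t=0$. It is a smooth affine group scheme with connected fibres, and it equals $\mathrm{SL}_n$ where $t\neq0$.

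**Theorem A.**

1. *For every field $k$, the group scheme $\mathcal G$ has no faithful representation over $k[[u,v,t]]$. In particular, it is not linear over $\mathbb A^3_k$, or over any étale neighbourhood of the origin.*
2. *Every regular noetherian ring $R$ of dimension at least $3$ admits a homomorphism $\mathbb Z[u,v,t]\to R$ such that $\mathcal G_R$ has no faithful representation.*

*Hence all smooth affine group schemes over a regular noetherian ring $R$ are linear if and only if $\dim R\le2$.*

**Theorem B.** *Let $k$ be any field.*

1. *The classifying stack $\mathbf B\mathcal G$ over $\mathbb A^3_k$ is smooth and of finite type over $k$, has affine diagonal, and does not have the resolution property. No quotient stack admits an étale morphism to $\mathbf B\mathcal G$ whose image contains the point above the origin.*
2. *There is a smooth stack of finite type over $k$, with affine diagonal and a dense open substack isomorphic to $\mathbb A^1\smallsetminus\{0\}$, on which every vector bundle is trivial and which does not have the resolution property.*

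**Theorem C.** *For every field $k$, the algebraic space $\mathrm{SL}_n/H$ over $\mathbb A^2_k$ is not a scheme. The affine Grassmannian of $\mathcal G$ over $\mathbb A^2_k$, with loop variable $t$, is not an ind-scheme.*

The link between these statements is the following criterion. It says that a Néron blowup is linear exactly when Chevalley's theorem holds for its centre.

**Theorem D.** *Let $B$ be a regular noetherian factorial domain, and let $J\subset\mathrm{SL}_{n,B}$ be any smooth closed subgroup. Let $\mathcal G_J$ be the Néron blowup of $\mathrm{SL}_{n,B[t]}$ in $J$ along $t=0$. The following are equivalent.*

- (a) *$\mathcal G_J$ is linear.*
- (b) *$\mathrm{SL}_n/J$ is a quasi-projective $B$-scheme.*
- (c) *$J$ is the scheme-theoretic stabilizer of a rank one direct summand in a representation of $\mathrm{SL}_{n,B}$.*

### Method, credits and scope

A representation of $\mathcal G$ attaches a lattice to each constant loop $g\in \mathrm{SL}_n$, and so defines a map from $\mathrm{SL}_n/H$ to projective space. We arrange that $H$ contains a matrix of order three with poles along $uv=0$. A short weight computation then forces every such map to contract a torus above the origin.

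The lattice construction is the standard one for the affine Grassmannian of $\mathrm{GL}_r$ [BL]. The idea of using a section of finite order that escapes to infinity comes from Raynaud's examples, and our matrix was suggested by the cyclic twist in non-projective toric threefolds. Theorem B(2) uses the algebraic form of Connes's tangent groupoid [Co, II.5].

As I recall it, the appendix of [PZ] attributes the third question to Raynaud and states a positive answer over excellent regular rings of dimension $2$. Theorem C shows that such a statement cannot hold for an arbitrary embedding. It does not conflict with the existence of *some* embedding of $H$ with quasi-affine quotient.

Our stacks have stabilizers of positive dimension. We do not answer Question 1 of [To], which concerns schemes and stacks with quasi-finite stabilizers.

## 2. Preliminaries

A *representation* of a group scheme over $R$ is a linear action on a finite projective $R$-module $V$. It is *faithful* if the map to $\mathrm{GL}(V)$ is a monomorphism. Quotients of groups are taken as fppf sheaves.

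### 2.1. Néron blowups

Let $f\in R$ be a non-zero-divisor and $G$ a smooth affine $R$-group. Let $J\subset G_{R/f}$ be a smooth closed subgroup, with ideal $I\subset R[G]$. The *Néron blowup* of $G$ in $J$ along $f=0$ is
$$G'=\operatorname{Spec}R[G][I/f].$$
We use the following facts from [MRR, Lemma 3.1 and Theorem 3.2].

**(N1)** $G'$ is a smooth affine $R$-group. The homomorphism $G'\to G$ is an isomorphism over $R[1/f]$ and factors through $J$ modulo $f$. If $G$ and $J$ have connected fibres, so does $G'$.

**(N2)** If $D$ is an $R$-algebra without $f$-torsion, then
$$G'(D)=\{g\in G(D): g\bmod f\in J(D/f)\}.$$
The formation of $G'$ commutes with base change to such a $D$.

### 2.2. Functions on $\mathrm{SL}_n$

The group $\mathrm{SL}_n$ acts on its coordinate ring by right translation, $(h\cdot\varphi)(g)=\varphi(gh)$. We need three standard facts.

**(S1)** Let $F_e\subset\mathbb Z[\mathrm{SL}_n]$ be the image of the polynomials of degree at most $e$ in the matrix entries $x_{ij}$. The associated graded ring is $\mathbb Z[x_{ij}]/(\det)$, which is torsion-free. So $\mathbb Z[\mathrm{SL}_n]$ is a free $\mathbb Z$-module, and each $F_e$ is a finite free direct summand stable under translation.

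**(S2)** Over a field $K$, the ring $K[\mathrm{SL}_n]$ is factorial and its unit group is $K^\times$. Hence $A[\mathrm{SL}_n]^\times=A^\times$ for every reduced ring $A$. Indeed, if $\varepsilon$ is a unit, the coordinates of $\varepsilon-\varepsilon(1)$ in a basis vanish in every residue field of $A$.

**(S3)** If $B$ is a noetherian factorial domain, so is $B[\mathrm{SL}_n]$. This follows from Nagata's criterion, since prime elements of $B$ remain prime. Thus every $B$-morphism $\mathrm{SL}_{n,B}\to\mathbb P^d_B$ has the form $(\varphi_0:\dots:\varphi_d)$, for functions $\varphi_j$ that generate the unit ideal.

### 2.3. Dimension at most two

We include the proof of the known half of the final assertion of Theorem A.

**Proposition 2.1.** *A flat affine group scheme $G$ of finite type over a regular noetherian ring $R$ of dimension at most $2$ is linear.*

*Proof.* We may assume that $R$ is a domain. The comodule $R[G]$ is the union of its finitely generated subcomodules. Choose one, $M$, that contains algebra generators of $R[G]$.

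Since $M$ is torsion-free, it is locally free on an open set $U$ whose complement has codimension at least $2$. The module $M'=\Gamma(U,\widetilde M)$ is the double dual of $M$. It is reflexive, hence projective because $\dim R\le 2$.

For every flat module $F$ we have $\Gamma(U,\widetilde F)=F$ and $\Gamma(U,\widetilde M\otimes\widetilde F)=M'\otimes F$. Taking $F=R[G]$ shows that $M'$ is a subcomodule of $R[G]$. Its elements are matrix coefficients of $M'$, so $G\to\mathrm{GL}(M')$ is a closed immersion. Finally, add a trivial representation to make $M'$ free. ∎

## 3. A matrix of order three

Put $B_0=\mathbb Z[u,v]$ and
$$
\sigma=\begin{pmatrix}0&0&u/v\\ v^2/u&0&0\\ 0&1/v&0\end{pmatrix}\in \mathrm{SL}_3\big(B_0[1/uv]\big).
$$
Let $c$ be the permutation matrix $e_1\mapsto e_2\mapsto e_3\mapsto e_1$, and let $T\subset\mathrm{SL}_3$ be the diagonal torus. Then $\sigma=c\tau_1$, $\sigma^2=c^2\tau_2$ and $\sigma^3=1$, where
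$$
\tau_1=\operatorname{diag}(v^2/u,\ 1/v,\ u/v),\qquad \tau_2=\operatorname{diag}(v/u,\ u/v^2,\ v).
$$

A *test ring* is a $B_0$-algebra $B$ that is a regular local ring of dimension $2$ with maximal ideal $(u,v)$. We write $K$ for its fraction field and $k$ for its residue field.

**Lemma 3.1.** *Let $B$ be a test ring and $\varphi\in B[\mathrm{SL}_3]$. Suppose that $\sigma\cdot\varphi=\varepsilon\varphi$ in $K[\mathrm{SL}_3]$ for some $\varepsilon\in K^\times$. Then the image of $\varphi$ in $k[\mathrm{SL}_3]$ is invariant under right translation by $T$. In particular, it is constant on $T_k$.*

*Proof.* We may assume $\varphi\ne0$. Then $\varepsilon^3=1$, so $\varepsilon\in B$. Write $\varphi=\sum_\chi\varphi_\chi$ according to the weight decomposition of $B[\mathrm{SL}_3]$ under $T$. For $i=1,2$,
$$
\sum_\chi\chi(\tau_i)\varphi_\chi=\tau_i\cdot\varphi=\varepsilon^i\,(c^{-i}\cdot\varphi)\in B[\mathrm{SL}_3].
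$$
Therefore each weight component $\chi(\tau_i)\varphi_\chi$ lies in $B[\mathrm{SL}_3]$.

Suppose that $\varphi_\chi$ is nonzero modulo $(u,v)$. Then one of its coordinates in a $B$-basis of $B[\mathrm{SL}_3]$ is a unit. It follows that $\chi(\tau_1)$ and $\chi(\tau_2)$ lie in $B$. Writing $\chi=(a_1,a_2,a_3)\in\mathbb Z^3/\mathbb Z(1,1,1)$, we have
$$
\chi(\tau_1)=u^{a_3-a_1}v^{2a_1-a_2-a_3},\qquad
\chi(\tau_2)=u^{a_2-a_1}v^{a_1-2a_2+a_3}.
$$
Since $u$ and $v$ are non-associate primes of $B$, the three integers
$$a_3-a_1,\qquad a_2-a_1,\qquad 2a_1-a_2-a_3$$
are nonnegative. Their sum is zero. So $a_1=a_2=a_3$, and $\chi$ is trivial. ∎

## 4. The subgroup $H$

We regard $\mathrm{SL}_3$ as the upper left block of $\mathrm{SL}_n$.

**Proposition 4.1.** *There are an integer $n$ and a smooth commutative closed subgroup $H\subset\mathrm{SL}_{n,B_0}$, with connected fibres of dimension $3$, such that:*

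- **(H1)** *$\sigma\in H(B_0[1/uv])$;*
- **(H2)** *the function $x_{11}-1$ vanishes on $H\otimes_{B_0}B_0/(u,v)$.*

*Proof.* Let $\Gamma=\{1,s,s^2\}$ be cyclic of order $3$. Let $C$ be the $\mathbb Z$-group scheme of units $z_0+z_1s+z_2s^2$ of the group algebra of $\Gamma$. It is a principal open subscheme of $\mathbb A^3_{\mathbb Z}$, so it is smooth and affine with connected fibres. It is commutative and contains the constant group $\Gamma$ as a closed subgroup.

The quotient $Q=C/\Gamma$ is a smooth affine $\mathbb Z$-group, and $\pi:C\to Q$ is a finite étale $\Gamma$-torsor.

Put $f=uv^2$. Let $C'$ and $Q'$ be the Néron blowups of $C_{B_0}$ and $Q_{B_0}$ in their trivial subgroups along $f=0$. By (N1), $C'$ is smooth with connected fibres. It is commutative of relative dimension $3$. We will embed it in $\mathrm{SL}_n$.

*Step 1: the induced homomorphism $\pi':C'\to Q'$.* The scheme $C\times_QQ'$ is a $\Gamma$-torsor over $Q'$. Modulo $f$, the map $Q'\to Q$ factors through the unit section, so this torsor restricts to $\Gamma\times Q'_{f=0}$.

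Delete the closed subset $\{s,s^2\}\times Q'_{f=0}$ from $C\times_QQ'$. The remaining open subscheme is flat over $B_0$. Its points in an $f$-torsion-free algebra $D$ are the elements of $C(D)$ congruent to $1$ modulo $f$. By (N2), it is $C'$.

Consequently $\pi'$ is étale and surjective, with kernel
$$
N=\operatorname{Spec}B_0\ \sqcup\ \operatorname{Spec}B_0[1/f]\ \sqcup\ \operatorname{Spec}B_0[1/f].
$$
The three components correspond to $1,s,s^2$.

*Step 2: a homomorphism $\alpha:C'\to\mathrm{GL}_3$.* The functions
$$y_0=(z_0-1)/f,\qquad y_1=z_1/f,\qquad y_2=z_2/f$$
are regular on $C'$. The nonzero entries of $f\sigma$ are $v^4,uv,u^2v$, and those of $f\sigma^2$ are $v^3,u^2,uv^3$. So
$$
\alpha=z_0+z_1\sigma+z_2\sigma^2=1+y_0f+y_1(f\sigma)+y_2(f\sigma^2)
$$
is a matrix of regular functions on $C'$, and $\alpha\equiv1\pmod{(u,v)}$.

Since $\sigma^3=1$, the map $\alpha$ is multiplicative and unital over $B_0[1/f]$. By flatness, it is so over $B_0$. Thus it is a homomorphism to $\mathrm{GL}_3$.

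*Step 3: $\alpha|_N$ is a closed immersion.* On the three components of $N$, it is given by the sections $1,\sigma,\sigma^{-1}$. The entries $1/v$ and $v^2/u$ of $\sigma$ generate $B_0[1/f]$ as a $B_0$-algebra. Hence $\sigma:\operatorname{Spec}B_0[1/f]\to\mathrm{GL}_{3,B_0}$ is a closed immersion. Composing with inversion gives the same for $\sigma^{-1}$. The three images are disjoint, because they lie in different cosets of the diagonal torus.

*Step 4: $(\alpha,\pi'):C'\to\mathrm{GL}_3\times Q'$ is a closed immersion.* We may check this after the étale surjective base change $\mathrm{GL}_3\times C'\to\mathrm{GL}_3\times Q'$. The map becomes
$$
N\times C'\longrightarrow\mathrm{GL}_3\times C',\qquad(\nu,z)\longmapsto(\alpha(z)\alpha(\nu),z).
$$
Up to the automorphism $(g,z)\mapsto(\alpha(z)^{-1}g,z)$ of the target, this is $\alpha|_N\times\mathrm{id}$. So Step 3 applies.

*Step 5: the embedding in $\mathrm{SL}_n$.* By Proposition 2.1, choose a closed embedding $Q\subset\mathrm{GL}_m$ over $\mathbb Z$. The formula
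$$
q\longmapsto\begin{pmatrix}q&(q-1)/f\\0&1\end{pmatrix}
$$
defines a homomorphism $Q'\to\mathrm{GL}_{2m}$. It is a closed immersion, since the entries of $(q-1)/f$ generate $B_0[Q']$ over $B_0[Q]$.

Put $n=2m+4$, and embed $\mathrm{GL}_3\times\mathrm{GL}_{2m}$ in $\mathrm{SL}_n$ by
$$(g,g')\longmapsto\operatorname{diag}\big(g,\ g',\ (\det g\det g')^{-1}\big).$$
Let $H$ be the image of $C'$. The point $s\in C'(B_0[1/f])$ satisfies $\alpha(s)=\sigma$ and $\pi'(s)=1$, which gives (H1). The congruence in Step 2 gives (H2). ∎

From now on, $\mathcal G=\mathcal G_H$ is the Néron blowup of $\mathrm{SL}_{n,B_0[t]}$ in this $H$ along $t=0$.

## 5. From representations to maps to projective space

Let $B$ be a noetherian ring and $J\subset\mathrm{SL}_{n,B}$ a smooth closed subgroup. For every $B$-algebra $A$, (N1) and (N2) give
$$
\mathcal G_J\big(A((t))\big)=\mathrm{SL}_n\big(A((t))\big),\qquad
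\mathcal G_J\big(A[[t]]\big)\cap\mathrm{SL}_n(A)=J(A).\tag{5.1}
$$
Let $\rho:\mathcal G_J\to\mathrm{GL}_r$ be a homomorphism defined over $B[[t]]$. By (5.1), each $g\in\mathrm{SL}_n(A)$ gives a matrix $\rho(g)\in\mathrm{GL}_r(A((t)))$, functorially in $A$.

**Proposition 5.1.** *There is a $B$-morphism $\Phi:\mathrm{SL}_{n,B}\to\mathbb P^d_B$ such that, for all $B$-algebras $A$ and all $g,g'\in\mathrm{SL}_n(A)$,*
$$
\Phi(g)=\Phi(g')\iff\rho(g^{-1}g')\in\mathrm{GL}_r(A[[t]]).
$$
*In particular, $\Phi(gh)=\Phi(g)$ for all $h\in J(A)$.*

*Proof.* Apply $\rho$ to the universal point of $\mathrm{SL}_{n,B}$. The resulting matrix and its inverse have poles in $t$ of order at most some $e\geq 1$. By functoriality, the same bound holds for all $A$ and $g$. With $L=A[[t]]^r$, we obtain
$$t^eL\subset\rho(g)L\subset t^{-e}L.$$

Put $M_g=t^{-e}L/\rho(g)L$. It is a quotient of $t^{-e}L/t^eL\cong A^{2er}$. Multiplication by $t^e$ identifies it with the cokernel of $t^e\rho(g)$ on $(A[t]/t^{2e})^r$. So its formation commutes with base change in $A$.

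In the exact sequence
$$
0\to M_g\to A((t))^r/\rho(g)L\to A((t))^r/t^{-e}L\to0,
$$
the last two modules are both isomorphic to $A((t))^r/L$, which is free over $A$. Hence $M_g$ is a finite projective $A$-module.

Thus $g\mapsto M_g$ defines a morphism to the finite disjoint union of the Grassmannians of quotients of $B^{2er}$. Let $\Phi$ be its composite with a closed embedding in projective space. Then $\Phi(g)=\Phi(g')$ if and only if $\rho(g)L=\rho(g')L$, which is the stated condition. The last assertion follows from (5.1). ∎

## 6. Proof of Theorem A

Regard $\mathbb Z[[t]]$ as a $B_0[t]$-algebra by setting $u=v=0$. By (N2), the matrix
$$\delta=\operatorname{diag}\big(1+t,\ (1+t)^{-1},\ 1,\dots,1\big)$$
is a point of $\mathcal G(\mathbb Z[[t]])$. Let $\gamma$ be its reduction modulo $t$ in $\mathcal G$. It is a $\mathbb Z$-point of the fibre of $\mathcal G$ at $u=v=t=0$.

The point $\gamma$ is nontrivial over every field. Indeed, by (H2), the ideal of $H$ contains a function $F\equiv x_{11}-1\pmod{(u,v)}$. The regular function $F/t$ on $\mathcal G$ vanishes on the unit section. It takes the value $1$ on $\delta$, and hence on $\gamma$.

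**Theorem 6.1.** *Let $B$ be a test ring with residue field $k$, and let $V$ be any representation of $\mathcal G$ over $B[[t]]$. Then $\gamma$ acts trivially on $V\otimes_{B[[t]]} k$.*

*Proof.* The module $V$ is free, so the representation is a homomorphism $\rho:\mathcal G\to\mathrm{GL}_r$ over $B[[t]]$. Let $\Phi$ be given by Proposition 5.1 for $J=H_B$. By (S3), its restriction to $\mathrm{SL}_{3,B}$ is $(\varphi_0:\dots:\varphi_d)$, where the $\varphi_j\in B[\mathrm{SL}_3]$ generate the unit ideal.

By (H1), we have $\Phi(g\sigma)=\Phi(g)$ on $\mathrm{SL}_{3,K}$. So there is a unit $\varepsilon$ of $K[\mathrm{SL}_3]$ with $\sigma\cdot\varphi_j=\varepsilon\varphi_j$ for all $j$. By (S2), $\varepsilon\in K^\times$. Lemma 3.1 now shows that $\Phi$ is constant on $T_k$.

Let $\tau\in T(k[T])$ be the universal point. Since $\Phi(\tau)=\Phi(1)$, Proposition 5.1 gives
$$\rho(\tau)\in\mathrm{GL}_r\big(k[T][[t]]\big).\tag{6.1}$$

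Over $k((t))$, the group $\mathcal G$ equals $\mathrm{SL}_n$, and $\rho$ restricts to a representation of $T$. Let $E_\chi\in M_r(k((t)))$ be its finitely many nonzero weight projectors. Then
$$\rho(\tau)=\sum_\chi\chi(\tau)E_\chi,\qquad\sum_\chi E_\chi=1.$$
The characters are linearly independent in $k[T]$. Comparing coefficients of negative powers of $t$ in (6.1) shows that every $E_\chi$ lies in $M_r(k[[t]])$.

Since $\delta\in T(k[[t]])$ and $\chi(\delta)\equiv1\pmod t$ for every $\chi$, we conclude that
$$\rho(\delta)=\sum_\chi\chi(\delta)E_\chi\equiv1\pmod t.$$
Therefore $\rho(\gamma)=1$. ∎

*Proof of Theorem A.* Part (1) follows from the case $B=k[[u,v]]$. The assertion about étale neighbourhoods follows by completion.

For (2), choose a prime $\mathfrak p\subset R$ of height $3$, with residue field $k$. Choose $u,v,t\in R$ forming a system of parameters of $R_{\mathfrak p}$. If $R_{\mathfrak p}$ has mixed characteristic $(0,p)$, take $u=p$. These elements define the homomorphism $\mathbb Z[u,v,t]\to R$.

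Let $\widehat R$ be the completion of $R_{\mathfrak p}$. By Cohen's structure theorem, it is finite over a subring $B[[t]]$ with the same residue field. Here $B=k[[u,v]]$ in equal characteristic. In mixed characteristic, $B=O[[v]]$, where $O$ is a Cohen ring with uniformizer $u=p$. In both cases $B$ is a test ring. By the Auslander–Buchsbaum formula, $\widehat R$ is free over $B[[t]]$.

Let $V$ be a representation of $\mathcal G_R$, and put $\widehat V=V\otimes_R\widehat R$. Restriction of scalars makes $\widehat V$ a representation of $\mathcal G$ over $B[[t]]$. By Theorem 6.1, $\gamma$ acts trivially on $\widehat V\otimes_{B[[t]]}k$, and hence on its quotient $V\otimes_Rk$. Since $\gamma\neq1$, the representation $V$ is not faithful.

The final assertion follows from (2) and Proposition 2.1. ∎

## 7. Homogeneous spaces

For a smooth closed subgroup $J\subset\mathrm{SL}_{n,B}$, the quotient $\mathrm{SL}_n/J$ is an algebraic space [St, 06PH]. It is smooth and of finite type over $B$, and it is separated because $J$ is closed.

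We use the following consequence of Zariski's main theorem [St, 0418, 02LR].

**(Z)** An algebraic space with a monomorphism, locally of finite type, to a scheme is a scheme. If the monomorphism is of finite type, it is quasi-affine.

*Proof of Theorem C.* Put $X=\mathrm{SL}_n/H$, and suppose that it is a scheme. Base change to the test ring $B=k[u,v]_{(u,v)}$, and let $q:\mathrm{SL}_{3,B}\to X_B$ be the orbit map.

Choose a closed point $\tau$ of $T_k$ with $x_{11}(\tau)\neq1$. By (H2), $q(\tau)$ and $q(1)$ are distinct closed points of the closed fibre. So there is an affine open $U\subset X_B$ containing $q(1)$ but not $q(\tau)$.

Since $X_B$ is separated, $q^{-1}(U)$ is affine. Its complement is therefore of pure codimension one [St, 0BCV]. By (S3), the complement is the zero set of a squarefree function $\varphi\in B[\mathrm{SL}_3]$.

Over $K$ we have $q(g\sigma)=q(g)$. So $\varphi$ and $\sigma\cdot\varphi$ are squarefree elements of $K[\mathrm{SL}_3]$ with the same zero set. By (S2), they differ by a factor in $K^\times$. By Lemma 3.1, $\varphi$ is constant on $T_k$. But it vanishes at $\tau$ and not at $1$, a contradiction.

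The affine Grassmannian $\mathrm{Gr}_{\mathcal G}$ is the fppf sheaf associated with
$$A\longmapsto\mathcal G(A((t)))/\mathcal G(A[[t]])$$
on $k[u,v]$-algebras. By (5.1), constant loops define a monomorphism $X\to\mathrm{Gr}_{\mathcal G}$.

Suppose that $\mathrm{Gr}_{\mathcal G}$ is a filtered union of schemes along closed immersions. The map from the affine scheme $\mathrm{SL}_n$ factors through one of these schemes, and hence so does the map from $X$. By (Z), $X$ is then a scheme, which we have excluded. ∎

*Proof of Theorem D.* We introduce a fourth condition.

- (d) There is a $B$-morphism $\Phi:\mathrm{SL}_{n,B}\to\mathbb P^d_B$ such that, on points in any $B$-algebra $A$, we have $\Phi(g)=\Phi(g')$ if and only if $g^{-1}g'\in J(A)$.

Condition (d) says that $\mathrm{SL}_n/J$ admits a monomorphism to some $\mathbb P^d_B$. By (Z), it is equivalent to (b).

*(a) implies (d).* Apply Proposition 5.1 to a closed embedding $\rho$. Since $A[[t]]\to A((t))$ is injective, a point of $\mathcal G_J(A((t)))$ lies in $\mathcal G_J(A[[t]])$ exactly when its image lies in $\mathrm{GL}_r(A[[t]])$. Now (d) follows from (5.1).

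*(d) implies (c).* Write $\Phi=(\varphi_0:\dots:\varphi_d)$ as in (S3). For large $e$, the vector $x=(\varphi_0,\dots,\varphi_d)$ lies in the representation $W=(F_e\otimes B)^{d+1}$. Evaluation at $1$ sends $x$ to a unimodular vector, so $Bx$ is a direct summand of $W$.

If $h\in\mathrm{SL}_n(A)$ stabilizes $Ax$, evaluation at $1$ gives $\Phi(h)=\Phi(1)$. Hence $h\in J(A)$.

Conversely, let $h$ be the universal point of $J$, defined over the reduced ring $A=B[J]$. The identity $\Phi(gh)=\Phi(g)$ gives $h\cdot x=\varepsilon x$ for some $\varepsilon\in A[\mathrm{SL}_n]^\times$. By (S2), $\varepsilon\in A^\times$. So $J$ stabilizes $Bx$.

*(c) implies (a).* The given rank one summand is free, since $B$ is factorial. After adding a trivial representation, we may assume that it is spanned by the first vector of a basis. Let $(m_{ij})$ be the matrix of the representation. The ideal of $J$ is generated by the $m_{i1}$ with $i>1$.

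Put $D=\operatorname{diag}(1,t,\dots,t)$. The entries of $D^{-1}(m_{ij})D$ are regular on $\mathcal G_J$, so by flatness this matrix defines a representation of $\mathcal G_J$. Its entries include the functions $m_{i1}/t$ with $i>1$, which generate the coordinate ring of $\mathcal G_J$ over $B[t][\mathrm{SL}_n]$. Its direct sum with the standard representation is therefore a closed embedding. ∎

## 8. Proof of Theorem B

### 8.1. The classifying stack

Work over $\mathbb A^3_k$. Since $\mathcal G$ is smooth and affine, $\mathbf B\mathcal G$ is smooth and of finite type over $k$, with affine diagonal. Vector bundles on it are representations of $\mathcal G$.

The fibre of $\mathcal G$ at the origin is an affine algebraic group over $k$, so it has a faithful representation $W$. Regard $W$ as a coherent sheaf on $\mathbf B\mathcal G$ supported above the origin. The element $\gamma$ acts nontrivially on $W$. By Theorem 6.1, it acts trivially on the fibre of every vector bundle. Hence $W$ is not a quotient of a vector bundle, and the resolution property fails.

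Now let $p:\mathcal W\to\mathbf B\mathcal G$ be an étale morphism, not necessarily representable, whose image contains the point above the origin. Suppose that $\mathcal W=[Z/\mathrm{GL}_r]$ with $Z$ an algebraic space.

Put $\Lambda=\bar k[[u,v,t]]$. Since $\Lambda$ is strictly henselian, the map $\operatorname{Spec}\Lambda\to\mathbf B\mathcal G$ given by the trivial torsor lifts to some $w\in\mathcal W(\Lambda)$. The homomorphism
$$\underline{\operatorname{Aut}}(w)\longrightarrow\mathcal G_\Lambda$$
is a base change of the diagonal of $p$, so it is étale. Thus $\underline{\operatorname{Aut}}(w)$ is smooth over $\Lambda$.

This group is also the stabilizer in $\mathrm{GL}_{r,\Lambda}$ of a $\Lambda$-point of $Z$. By (Z), it is a separated group scheme with a faithful representation. Let $G^\circ$ be its fibrewise identity component, which is an open subgroup scheme [SGA3, VI$_B$, 3.10].

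The map $G^\circ\to\mathcal G_\Lambda$ is étale. It is surjective, because $\mathcal G$ has connected fibres. On the generic fibre it is an étale isogeny from a smooth connected group onto $\mathrm{SL}_n$. Such an isogeny is central, and hence an isomorphism because $\mathrm{SL}_n$ is simply connected.

The kernel is therefore a separated étale $\Lambda$-group with trivial generic fibre. Its unit section is open and closed. The complement of this section is étale over $\Lambda$ with empty generic fibre, so it is empty.

Thus $G^\circ\cong\mathcal G_\Lambda$, and $\mathcal G_\Lambda$ has a faithful representation. This contradicts Theorem A(1), and proves Theorem B(1). ∎

### 8.2. A stack with only trivial vector bundles

Fujino and Payne [FP] constructed a smooth complete toric threefold $Y$ on which every nef line bundle is trivial. This property depends only on the fan, so such a $Y$ exists over $k$. Every morphism from $Y$ to a projective $k$-scheme factors through a $k$-point.

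**Construction.** Put $P=Y\times\mathbb A^1$, with coordinate $t$ on $\mathbb A^1$. Let $\mathbb D$ be the dilatation of $Y\times Y\times\mathbb A^1$ in $\Delta_Y\times\{0\}$ along $t=0$. It is affine over $Y\times Y\times\mathbb A^1$.

By [MRR, Proposition 2.16(4)], the dilatation of a smooth relative scheme in a centre that is smooth over the divisor is again smooth. Applied with base $P$, this shows that both projections $\mathbb D\to P$ are smooth.

By the universal property [MRR, Proposition 2.6], for every flat $\mathbb A^1$-scheme $S$,
$$\mathbb D(S)=\{(y,y')\in Y(S)^2: y\equiv y'\bmod t\}.$$
This is an equivalence relation. The schemes $P$ and $\mathbb D$, and the iterated fibre products of $\mathbb D$ over $P$, are flat over $\mathbb A^1$. So $\mathbb D\rightrightarrows P$ is a smooth groupoid. Put
$$\mathcal X=[P/\mathbb D].$$

The stack $\mathcal X$ is smooth and of finite type over $k$. Its diagonal is affine, because $\mathbb D\to P\times_kP$ is affine. Over $t\neq0$ we have $\mathbb D=P\times_{\mathbb A^1}P$. Hence the dense open substack $\mathcal X_{t\ne0}$ is $\mathbb A^1\smallsetminus\{0\}$.

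**Vector bundles.** Let $E$ be a vector bundle of rank $r$ on $\mathcal X$, and trivialize it on $\mathbb A^1\smallsetminus\{0\}$. This realizes its pullback $E_P$ as an $\mathcal O_Y[t]$-submodule of $\mathcal O_Y[t^{\pm1}]^r$. For some $e$,
$$t^e\mathcal O_Y[t]^r\subset E_P\subset t^{-e}\mathcal O_Y[t]^r.$$

The second inclusion is a map of vector bundles on $P$ that is injective on every fibre of $P\to Y$. By the local flatness criterion, its cokernel is flat over $Y$. The cokernel is therefore a locally free quotient of $\mathcal O_Y^{2er}$, and it defines a morphism from $Y$ to a Grassmannian.

This morphism is constant. Hence $E_P=\mathcal O_Y\otimes_kM$ for some $k[t]$-lattice $M\subset k[t^{\pm1}]^r$.

A $k[t]$-basis of $M$ trivializes $E_P$. This trivialization is compatible with the descent datum on $\mathbb D_{t\neq0}$, because it is pulled back from $\mathbb A^1\smallsetminus\{0\}$. It is then compatible on all of $\mathbb D$, because $\mathbb D$ is flat over $\mathbb A^1$. So $E$ is trivial.

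**Failure of the resolution property.** Choose $y\in Y(k)$. The stabilizer $G_y$ of $(y,0)$ is the fibre of $\mathbb D$ over $(y,y,0)$. This fibre is an affine $3$-space [MRR, Proposition 2.9], so $G_y$ is a nontrivial affine algebraic group.

The two projections $\mathbb D\to P$ agree modulo $t$. Hence $(y,0)$ defines a closed substack $\mathbf BG_y\subset\mathcal X$. A nontrivial representation of $G_y$ is a coherent sheaf on $\mathcal X$ that is not a quotient of a trivial bundle. It is therefore not a quotient of any vector bundle. This proves Theorem B(2). ∎
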